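\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\one}{\mathbf1}
\title{Quantum percolation on nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Consider Bernoulli bond percolation on a transitive graph whose two-point
function stays bounded on $\ell^2$ beyond the critical point. We prove that,
on an interval of supercritical parameters, the adjacency operator has pure
point spectrum and is exponentially dynamically localized at all energies.
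The hypothesis is a theorem of Hutchcroft for nonamenable hyperbolic graphs.
Combined with a recent preprint of OpenAI, our result gives $p_c<p_\ac$ on
every nonamenable transitive graph.
\end{abstract}
\maketitle

\section{Introduction and main results}

Once the parameter $p$ of Bernoulli percolation exceeds $p_c$, a classical
particle can travel to infinity along open edges. A quantum particle may
still be trapped by interference. Whether this happens is the quantum
percolation problem \cite{dGLM,KE}. Becker and Oltman \cite{BO} recently
showed that on regular trees there is no absolutely continuous spectrum just
above $p_c$. We treat nonamenable graphs with cycles, such as the regular
tilings of the hyperbolic plane, and prove that their slightly supercritical
clusters are localized at every energy.

Let $G=(V,\mathcal E)$ be an infinite, connected, locally finite, simple
graph. Assume that $G$ is quasi-transitive, meaning that its automorphism
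group has finitely many orbits on $V$. Under $\PP_p$, each edge $e$ is open
($\omega_e=1$) with probability $p$, independently of the others. The
operator we study is
\[
 (A_\omega\psi)(x)=\sum_{y\sim x}\omega_{xy}\psi(y),\qquad \psi\in\ell^2(V).
\]
Write $d_G$ for the distance in $G$ and $d_\omega\geq d_G$ for the length of
a shortest open path. We write $u\leftrightarrow v$ if
$d_\omega(u,v)<\infty$. Our hypothesis is Hutchcroft's $L^2$ boundedness
condition \cite{Hyp,L2}, usually written $p_c<p_{2\to2}$:
\begin{equation}\label{eq:L2}
 \text{for some }p_2>p_c,\text{ the matrix }
 T(u,v)=\PP_{p_2}(u\leftrightarrow v)\text{ is bounded on }\ell^2(V).
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that all degrees of $G$ are at least three and that \eqref{eq:L2}
holds. There are $\varepsilon,c,C>0$ such that, for
$p_c<p\leq p_c+\varepsilon$, every $o\in V$ and every integer $r\geq0$,
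\begin{equation}\label{eq:main}
 \E_p\Bigl[\,\sup_{|f|\leq1}\ \sum_{x:\,d_\omega(o,x)>r}
 |\langle\delta_x,f(A_\omega)\delta_o\rangle|^2\Bigr]\leq Ce^{-cr},
\end{equation}
where the supremum is over Borel functions. For these $p$, almost surely
$\ell^2(V)$ has an orthonormal basis of exponentially decaying eigenfunctions
of $A_\omega$.
\end{theorem}

The choice $f(E)=e^{-itE}$ shows that a particle started at $o$ remains near
$o$ for all time. Define the quantum percolation threshold by
\[
 p_\ac(G)=\inf\{p:\PP_p(A_\omega\text{ has absolutely continuous spectrum})>0\},
 \qquad\inf\varnothing=+\infty.
\]
Recall that $G$ is nonamenable if $|\partial K|/|K|$ is bounded away from
zero over finite nonempty $K\subset V$. Hutchcroft proved \eqref{eq:L2} when
$G$ is nonamenable and Gromov hyperbolic \cite{Hyp}, and when its automorphism
group has a quasi-transitive nonunimodular subgroup \cite{Nonuni,L2}. The
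preprint \cite{OpenAI} establishes \eqref{eq:L2} for every nonamenable
quasi-transitive graph.

\begin{corollary}\label{cor:main}
The conclusions of Theorem~\ref{thm:main}, and the inequality
$p_c(G)<p_\ac(G)$, hold
\begin{enumerate}
\item[(a)] for every nonamenable, Gromov hyperbolic, transitive graph, and for
the product of $\mathbb Z^d$ with a regular tree of degree at least three;
\item[(b)] by \cite{OpenAI}, for every nonamenable transitive graph. This
includes all Cayley graphs of finitely generated nonamenable groups.
\end{enumerate}
\end{corollary}

Our contribution is Theorem~\ref{thm:main}. Only part (b) of the corollary
depends on \cite{OpenAI}, whose statement we quote without re-examining its
proof. We do not estimate $\varepsilon$, and we do not prove that absolutely
continuous spectrum appears for larger $p$.

\subsection{The strategy of the proof}
The starting point is the mechanism of \cite{BO}. A vertex on a path may carry
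one pendant leaf or none. The two corresponding transfer matrices have
quotients that are parabolic with different fixed points. The resulting
ping-pong gives a gain that does not weaken as $p\downarrow p_c$, while the
branching of the infinite cluster disappears in that limit. Becker and Oltman
make this comparison at a fixed energy, inside the distributional equation for
the resolvent of a tree.

A graph with cycles has no such equation, so we make the comparison along
paths. From the two decorations we build sixteen decorated paths in ping-pong
position. If a solution decreases across one of them, its incoming direction
reveals which one it is. If it increases, its outgoing direction does.

Suppose that $n$ independently decorated paths of this kind separate $o$ from
$x$, and that an eigenfunction is large at both vertices. We cut the graph
where the eigenfunction is smallest. The part with fewer decorated paths fixes
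the energy, up to a controlled number of choices, so precisely that half of
the decorations in the other part can be read off from the rest. The event
therefore has probability exponentially small in $n$. This count covers all
energies in an interval at once and does not depend on the rest of the graph.

Condition \eqref{eq:L2} supplies the decorated paths. We show that, with
exponentially few exceptions, vertices at distance $r$ in a cluster are
separated by at least $\eta r$ of them, where $\eta$ does not depend on
$p$. The expected number of such vertices grows at an exponential rate that
tends to zero as $p\downarrow p_c$, so the gain wins.

\subsection{Relation to earlier work}
The closest result is \cite{BO}, which concerns regular trees and absolutely
continuous spectrum only. In the opposite direction, absolutely continuous
spectrum exists on regular trees for $p$ near one \cite{Bordenave} and on
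Poisson Galton--Watson trees of large mean degree \cite{AB}. Finitely
supported eigenfunctions on infinite clusters were found in \cite{KE,CCFST};
they do not exclude continuous spectrum. We know of no earlier proof that
$p_c<p_\ac$ on a nonamenable transitive graph other than a tree.

The fractional moment method \cite{AM} tolerates exponential volume growth
but requires regular disorder. Localization for Bernoulli potentials is known
on the line \cite{CKM,SVW} and near spectral edges in higher dimensions
\cite{BoK,DS,LLZ}. Those proofs use polynomial volume growth.

Several of our steps have precedents. Bourgain and Kenig \cite{BoK} count
Bernoulli configurations with an eigenvalue in a small window, using Sperner's
lemma. Gou\"ezel \cite{Gouezel} uses large ping-pong families to control
products with arbitrary intermediate factors. The bound \eqref{eq:long} on
long open paths is essentially Hutchcroft's \cite{L2}.
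Proposition~\ref{prop:gates} is a pattern theorem in the manner of Kesten
\cite{Kesten} and Madras \cite{Madras}, proved by local changes at pivotal
edges as in \cite{AG}.

Section~\ref{sec:analytic} constructs the decorated paths and proves the
counting estimate. Section~\ref{sec:graph} finds these paths in percolation
clusters and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{Notation and analytic estimates}\label{sec:analytic}
This section concerns finite graphs and does not involve percolation.

\subsection{Notation}
A word $w\in\{0,1\}^\ell$ is \emph{admissible} if any two of its ones are at
distance at least three. A \emph{wire with word $w$} in a graph is a path
$v_0,\ldots,v_{\ell+1}$ with the following property. For $1\leq t\leq\ell$,
the neighbors of $v_t$ are $v_{t-1}$, $v_{t+1}$ and, if $w_t=1$, one further
vertex of degree one, called a leaf. For a real function $\psi$ put
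\[
 \psi_t=\psi(v_t),\qquad \Psi_t=(\psi_{t+1},\psi_t)\in\R^2 .
\]
Suppose that $\psi$ satisfies the eigenvalue equation of the adjacency
operator, with energy $E\neq0$, at $v_1,\ldots,v_\ell$ and at the leaves.
Eliminating the leaves gives $\Psi_t=F_{w_t}\Psi_{t-1}$, where
\[
 F_0=\begin{pmatrix}E&-1\\1&0\end{pmatrix},\qquad
 F_1=\begin{pmatrix}E-E^{-1}&-1\\1&0\end{pmatrix}.
\]
In these coordinates the two parabolic maps of \cite{BO} are
\begin{equation}\label{eq:parabolic}
 F_1F_0^{-1}=\begin{pmatrix}1&-E^{-1}\\0&1\end{pmatrix},\qquad
 F_0^{-1}F_1=\begin{pmatrix}1&0\\E^{-1}&1\end{pmatrix}.
\end{equation}

Given an interval $I$ and a set $\W$ of words of length $\ell$, a \emph{wire
solution} is a triple $(w,E,\psi)$ such that $w\in\W$, $E\in I$, the
eigenvalue equation holds at $v_1,\ldots,v_\ell$ and at the leaves, and
$0<\|\Psi_t\|\leq1$ for $0\leq t\leq\ell$. Its \emph{least amplitude} is
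$a=\min_t\|\Psi_t\|$.

\subsection{Two decorations and a ping-pong family}

\begin{lemma}\label{lem:wire}
For every $E_0\in\R$ there are an open interval $I\ni E_0$, a constant
$\theta>0$, and a set $\W$ of sixteen admissible words, all with the same
length $\ell$ and the same number of ones, with the following property. The
wire solutions can be divided into types $-$ and $+$ so that any two of them
with $w\neq\tilde w$ satisfy
\begin{align}
 |\det(\Psi_0,\tilde\Psi_0)|+|E-\tilde E|&\geq\theta a\tilde a
 &&\text{if both have type }-,\label{eq:minus}\\
 |\det(\Psi_\ell,\tilde\Psi_\ell)|+|E-\tilde E|&\geq\theta a\tilde a
 &&\text{if both have type }+.\label{eq:plus}
\end{align}
\end{lemma}

\begin{proof}
\emph{The case $E_0\neq0$.} Let $S$ be the semigroup generated by $F_0$ and
$F_0F_1F_0$ at energy $E_0$. Its elements are transfer matrices of admissible
words. The group generated by $S$ contains the matrices \eqref{eq:parabolic}.
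It is therefore unbounded, and all its orbits on the projective line are
infinite. The closure of a bounded subsemigroup of $\mathrm{SL}_2(\R)$ is a
group, and a finite set mapped into itself by $S$ or $S^{-1}$ is invariant
under the whole group. Hence $S$ is unbounded, and all orbits of $S$ and of
$S^{-1}$ are infinite.

Choose $h_k\in S$ such that $\|h_k\|\to\infty$ and $h_k/\|h_k\|$ converges.
The limit has rank one; call its image $\mathfrak u$ and its kernel
$\mathfrak s$. Choose $g,g'\in S$ such that the lines $g\mathfrak u$ and
$g'^{-1}\mathfrak s$ differ from each other and from $\mathfrak u$ and
$\mathfrak s$. For large $k$ the matrix $gh_kg'$ is hyperbolic, with fixed
points close to these two lines. We thus obtain a hyperbolic $\alpha\in S$
fixing neither $\mathfrak u$ nor $\mathfrak s$. Put
\[
 g_i=\alpha^ih_k\alpha^{15-i},\qquad 0\leq i\leq15.
\]
These matrices come from words of equal length with equally many ones. As
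$k\to\infty$, the compact sets of directions
\[
 K_i^-=\{[v]:\|g_iv\|\leq2\|v\|\},\qquad
 K_i^+=\{[v]:\|g_i^{-1}v\|\leq2\|v\|\}
\]
shrink to $\alpha^{i-15}\mathfrak s$ and $\alpha^i\mathfrak u$, respectively.
Fix $k$ so large that the $K_i^-$ are pairwise disjoint, and likewise the
$K_i^+$. Let $\W$ consist of the sixteen words. Choose $I\not\ni0$ so small
that their transfer matrices, and the inverses, stay within distance one of
their values at $E_0$.

Give a wire solution type $-$ if $\|\Psi_\ell\|\leq\|\Psi_0\|$, and type $+$
otherwise. For the $i$th word, type $-$ forces $[\Psi_0]\in K_i^-$ and type
$+$ forces $[\Psi_\ell]\in K_i^+$. This proves \eqref{eq:minus} and
\eqref{eq:plus}.

\emph{The case $E_0=0$.} Take the words $0^{2i}\,1001\,0^{30-2i}$ for
$0\leq i\leq15$, and let $I$ be a small neighborhood of zero. The implied
constants below are absolute. With $b=2i+1$, the leaves are attached at $v_b$
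and $v_{b+3}$, and
\begin{equation}\label{eq:middle}
 \psi_b=E\psi_{b+1}-\psi_{b+2},\qquad \psi_{b+3}=E\psi_{b+2}-\psi_{b+1}.
\end{equation}
If $E=0$, the equations at the leaves give $\psi_b=\psi_{b+3}=0$, so
$\Psi_{b+1}=0$. Thus every wire solution has $E\neq0$.

Assign type $-$ if $|\psi_b|\geq|\psi_{b+3}|$, and type $+$ otherwise. For
type $-$, \eqref{eq:middle} gives $a\leq\|\Psi_{b+1}\|=O(|\psi_b|)$. Hence
\[
 \psi_{b-1}=(E-E^{-1})\psi_b-\psi_{b+1}=-\frac{\psi_b}{E}\bigl(1+O(E)\bigr).
\]
Since $F_0^{-2}=-\left(\begin{smallmatrix}1&-E\\E&1-E^2\end{smallmatrix}\right)$,
it follows that
\begin{equation}\label{eq:entrance}
 \Psi_0=F_0^{-2i}\Psi_{b-1}
 =\pm\frac{\psi_b}{E}\bigl(-(i+1)E+O(E^2),\ 1+O(E)\bigr).
\end{equation}
As $\|\Psi_0\|\leq1$, we also have $a=O(|E|)$.

Consider two solutions of type $-$ with $i\neq\tilde\imath$. If
$|E-\tilde E|\geq a\tilde a$, then \eqref{eq:minus} holds with $\theta=1$.
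Otherwise $|E-\tilde E|=O(|E\tilde E|)$, so $\tilde E=E+O(E^2)$. By
\eqref{eq:entrance},
\[
 |\det(\Psi_0,\tilde\Psi_0)|
 =\frac{|\psi_b\tilde\psi_{\tilde b}|}{|E\tilde E|}
 \bigl(|i-\tilde\imath|\,|E|+O(E^2)\bigr)
 \geq\frac{c\,a\tilde a}{|E|}\geq a\tilde a
\]
when $I$ is small enough. Reversing the wire preserves $\W$ and gives
\eqref{eq:plus}.
\end{proof}

\subsection{An exclusion criterion for distant peaks}
For a finite graph, let $\Pi_E$ be the orthogonal projection onto the
eigenspace of its adjacency operator at $E$.

\begin{proposition}\label{prop:chain}
Let $I,\W,\theta,\ell$ be as in Lemma~\ref{lem:wire}. Let $X$ be a finite
connected graph with vertices $o,x$ and $n\geq1$ edge-disjoint wires. Assume
that the path edges of each wire separate $o$ from $x$, with $v_0$ on the side
of $o$. Let the $n$ words be independent and uniform on $\W$, and let the rest
of $X$ be fixed. Then
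\[
 \E\max_{E\in I}|\langle\delta_x,\Pi_E\delta_o\rangle|\leq C\,2^{-n/11},
\]
where $C$ depends only on $\ell$ and $\theta$.
\end{proposition}

\begin{proof}
Number the wires from $o$ to $x$ and call their words $w^1,\ldots,w^n$. For a
path edge $e=(y,y')$ of a wire, let $X_e^-\ni o,y$ and $X_e^+\ni x,y'$ be the
two sides of $e$, and put $\Psi_e=(\psi(y'),\psi(y))$. Let $\psi$ and
$\tilde\psi$ be real eigenfunctions for two choices of words, with energies
$E$ and $\tilde E$. Suppose that the two choices give the same graph on one
side $Y\in\{X_e^-,X_e^+\}$. Summation by parts over $Y$ gives
\begin{equation}\label{eq:green}
 |\det(\Psi_e,\tilde\Psi_e)|
 =|E-\tilde E|\,\Bigl|\sum_{z\in Y}\psi(z)\tilde\psi(z)\Bigr|.
\end{equation}

Fix $0<\kappa<1$, and call a choice of words \emph{bad} if the maximum in the
statement is at least $\kappa$. For each bad choice fix a maximizing $E$ and
set $\psi=\Pi_E\delta_o/\|\Pi_E\delta_o\|$. Then
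$|\psi(o)\psi(x)|\geq\kappa$, so both $|\psi(o)|$ and $|\psi(x)|$ are at
least $\kappa$.

No $\Psi_e$ vanishes. Otherwise $\psi\one_{X_e^+}$ would lie in the eigenspace
at $E$ and be orthogonal to $\delta_o$. It would then be orthogonal to $\psi$,
which contradicts $\psi(x)\neq0$. Thus $\psi$ restricts to a wire solution on
every wire. Let $a>0$ be the minimum of $\|\Psi_e\|$ over the path edges of
all the wires, and fix an edge $e$ attaining it.

\medskip\noindent\textbf{Fixing the energy.}
Let $e$ belong to wire $m+1$. We treat the case $m\geq(n-1)/2$; the other case
follows by exchanging the roles of $o$ and $x$. Divide the projective line
into $O(\theta^{-1}\kappa^{-2})$ arcs of angular length at most
$\beta=\theta\kappa^2/10$. Fix $e$, the words $w^{m+1},\ldots,w^n$, and an arc
containing $[\Psi_e]$. Let $\F\subset\W^m$ be the set of bad choices with
these data, and suppose it is nonempty. We identify members of $\F$ with their
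eigenfunctions and choose signs so that $\psi(x)\geq\kappa$.

All members have the same graph $X_e^+$. Write
$\langle\cdot,\cdot\rangle_+$ for the inner product on it. Then
\[
 \sum_{\psi,\tilde\psi\in\F}\langle\psi,\tilde\psi\rangle_+
 =\Bigl\|\sum_{\psi\in\F}\psi\one_{X_e^+}\Bigr\|^2\geq\kappa^2|\F|^2 .
\]
Each term is at most one, so at least $\kappa^2|\F|^2/2$ ordered pairs have
inner product at least $\kappa^2/2$. For at least half of these pairs,
$a\leq\tilde a$. Hence there are a member $\psi_*$ and a set $\F'\subset\F$
with
\[
 |\F'|\geq\frac{\kappa^2}{4}|\F|,\qquad
 \langle\psi_*,\psi\rangle_+\geq\frac{\kappa^2}{2}
 \quad\text{and}\quad a_*\leq a\qquad(\psi\in\F').
\]
By \eqref{eq:green} at $e$, each $\psi\in\F'$ satisfies
$|E-E_*|\leq2\kappa^{-2}\beta\,a\,a_*$. Therefore
\begin{equation}\label{eq:pinned}
 |E-\tilde E|\leq2\kappa^{-2}\beta\,a_*(a+\tilde a)
 \leq\tfrac25\theta a\tilde a\qquad(\psi,\tilde\psi\in\F').
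\end{equation}

\medskip\noindent\textbf{Reading off the words.}
Take two distinct members of $\F'$, and let $i$ be the first wire on which
their words differ. Apply \eqref{eq:green} on the side of $o$, at the first
edge of wire $i$. The determinant there is at most $|E-\tilde E|$ in absolute
value. The least amplitudes on wire $i$ are at least $a$ and $\tilde a$. So
\eqref{eq:pinned} and \eqref{eq:minus} show that the two members do not both
have type $-$ on wire $i$. In the same way, using the side of $x$ and
\eqref{eq:plus}, they do not both have type $+$ on the last wire on which they
differ.

Now fix the sequence of types on the first $m$ wires. If at least $m/2$ types
are $-$, a member of $\F'$ with this sequence is determined by its words on
the wires of type $+$. Otherwise it is determined by its words on the wires of
type $-$. Thus $|\F'|\leq2^m16^{m/2}$, and
\[
 16^{-m}|\F|\leq4\kappa^{-2}2^{-m}.
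\]
Averaging over the fixed words and summing over $e$ and the arcs gives
$\PP(\text{bad})\leq Cn\kappa^{-4}2^{-n/2}$. The expectation in the statement
is at most $\kappa+\PP(\text{bad})$. Take $\kappa=2^{-n/10}$.
\end{proof}

\section{The nonamenable-graph argument}\label{sec:graph}
Assume the hypotheses of Theorem~\ref{thm:main}, and let $\Delta$ be the
maximum degree. Note that $0<p_c<p_2<1$. All constants are independent of the
root $o$, and of $p$ in the ranges indicated.

\subsection{Cluster growth and long cycles}
We use two standard results. The first is the BK inequality \cite{BK}. For
increasing events with finite witnesses, the probability that they occur on
disjoint sets of open edges is at most the product of their probabilities. The
second is sharpness on quasi-transitive graphs \cite{AV}: for $p<p_c$, the
expected size of every cluster is finite.

Put $B_\omega(u,r)=\{v:d_\omega(u,v)\leq r\}$. Given $D\geq1$, let
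$\mathcal D_m(u,v)$ be the event that, for some $y,y'$ with
$d_G(y,y')\leq D$, there are three edge-disjoint open paths as follows. One is
a self-avoiding path from $u$ to $v$ with at least $m$ vertices, one joins $u$
to $y$, and one joins $y'$ to $v$.

\begin{lemma}\label{lem:perc}
For each $\delta>0$ there are $p(\delta)>p_c$ and $B_\delta\geq1$ such that
\begin{equation}\label{eq:growth}
 \E_p|B_\omega(u,r)|\leq B_\delta e^{\delta r}\qquad(p\leq p(\delta)).
\end{equation}
There are $c_0>0$ and, for each $D$, a constant $C_D\geq1$ such that
\begin{equation}\label{eq:cycle}
 \sum_v\PP_p(\mathcal D_m(u,v))\leq C_De^{-c_0m}\qquad(p\leq p_2).
\end{equation}
\end{lemma}

\begin{proof}
Let $p'=p_ce^{-\delta/2}$ and $p(\delta)=\min(p_2,p_ce^{\delta/2})$. By
monotonicity we may take $p=p(\delta)$. Keeping each open edge with
probability $p'/p$ gives
$\PP_{p'}(u\leftrightarrow v)\geq(p'/p)^r\PP_p(d_\omega(u,v)\leq r)$. Summing
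over $v$ and using sharpness proves \eqref{eq:growth}.

Let $T_m(u,v)$ be the probability that some open self-avoiding path from $u$
to $v$ has at least $m$ vertices. Cutting such a path at $k$ of its vertices
and applying BK gives $\binom mkT_m\leq T^{k+1}$ entrywise. Multiply by $t^k$,
where $t=(2\|T\|)^{-1}$, and sum over $k$. This yields
\begin{equation}\label{eq:long}
 \|T_m\|\leq2\|T\|e^{-c_0m},\qquad c_0=\log(1+t).
\end{equation}
The matrix $J(y,y')=\one\{d_G(y,y')\leq D\}$ has norm at most $\Delta^{D+1}$.
By BK and Cauchy--Schwarz, the sum in \eqref{eq:cycle} is at most
\[
 \sum_vT_m(u,v)\,(TJT)(u,v)\leq\|T_m\|\,\|T\|^2\Delta^{D+1}.\qedhere
\]
\end{proof}

\subsection{The blocks along a shortest open path}
Suppose that $d_\omega(o,x)=r$. Let $\gamma$ be the first shortest open path
from $o$ to $x$ in a fixed enumeration of paths. A \emph{bridge} is an open
edge lying on no open cycle. The components of the cluster that remain after
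all bridges are removed are its \emph{blocks}. A block may be a single vertex,
and every edge of a block lies on a cycle in that block.

Let $Q_0,\ldots,Q_q$ be the blocks met by $\gamma$, in order. For $i\leq j$,
the vertices of $\gamma$ in $Q_i\cup\cdots\cup Q_j$ form a subpath, the
\emph{span} of $[i,j]$. Given $D$ and $R$, call $[i,j]$ a \emph{defect} if
\[
 d_G(Q_i,Q_j)\leq D\quad\text{and its span has at least $R$ vertices.}
\]
The case $i=j$ is allowed. Call $x$ \emph{straight} if the spans of defects
cover at most half of the vertices of $\gamma$.

\begin{lemma}\label{lem:straight}
For every $D$ there are $R$, $C$ and $p_1\in(p_c,p_2]$ such that
\[
 \sum_x\PP_p\bigl(d_\omega(o,x)=r,\ x\text{ is not straight}\bigr)
 \leq Ce^{-c_0r/8}\qquad(p\leq p_1).
\]
\end{lemma}

\begin{proof}
Let $[i,j]$ be a defect whose span runs from $u$ to $v$ and has $m$ vertices.
Let $Y$ consist of $Q_i,\ldots,Q_j$ and the bridges between them. Add an
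auxiliary edge joining vertices $y\in Q_i$ and $y'\in Q_j$ with
$d_G(y,y')\leq D$. In the resulting graph no single edge separates $u$ from
$v$. By Menger's theorem they are joined by two edge-disjoint self-avoiding
paths. One of them avoids the auxiliary edge, and it has at least $m$ vertices
because $\gamma$ is a shortest open path. Hence $\mathcal D_m(u,v)$ occurs on
the edges of $Y$.

A minimal cover by intervals splits into two families of disjoint intervals.
So if $x$ is not straight, there are $k\leq(r+1)/R$ defects with disjoint
spans containing at least $(r+1)/4$ vertices in total. Their graphs $Y$ and
the $k+1$ remaining pieces of $\gamma$ are edge-disjoint.

Fix the positions of the spans in $\{0,\ldots,r\}$. Apply BK and sum over the
endpoints, using \eqref{eq:cycle} for the defects and \eqref{eq:growth} for the
other pieces. For $R\geq4$ there are at most $e^{(r+1)h(2/R)}$ choices of
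positions, where $h(t)=-t\log t-(1-t)\log(1-t)$. The sum in the lemma is
therefore at most
\[
 e^{(r+1)h(2/R)}\,B_\delta\,(B_\delta C_D)^{(r+1)/R}\,
 e^{\delta r}\,e^{-c_0(r+1)/4}.
\]
Take $\delta=c_0/16$ and $p_1=p(\delta)$. Then choose $R$ so that
$h(2/R)+R^{-1}\log(B_\delta C_D)\leq c_0/16$.
\end{proof}

\subsection{A positive density of separating wires}
Fix $I,\W,\ell$ from Lemma~\ref{lem:wire}. A \emph{slot} is an oriented
geodesic $\sigma=(v_0,\ldots,v_{\ell+1})$ of $G$. For each slot and each
$1\leq t\leq\ell$, fix a neighbor $v_t^*$ of $v_t$ outside $\sigma$. One exists
because a geodesic has no chords and all degrees are at least three. Since
$\sigma$ is a geodesic, $v_t^*\neq v_{t'}^*$ when $|t-t'|\geq3$.

Put $Z(\sigma)=\{v_t,v_t^*:1\leq t\leq\ell\}$, and let $\mathcal E(\sigma)$ be
the set of edges with an endpoint in $Z(\sigma)$. The slot \emph{carries}
$w\in\W$ if the open edges of $\mathcal E(\sigma)$ are exactly the edges of
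$\sigma$ and the edges $v_tv_t^*$ with $w_t=1$. In that case it is a wire with
word $w$ in the open graph.

A slot is a \emph{gate} for $x$ if it carries a word of $\W$, if
$o\leftrightarrow x$, and if each of its path edges separates $o$ from $x$ in
the open graph, with $v_0$ on the side of $o$. Let $N(x)$ be the number of
gates for $x$.

\begin{proposition}\label{prop:gates}
There are $\eta,c,C>0$ and $p_3>p_c$ such that
\[
 \sum_x\PP_p\bigl(d_\omega(o,x)=r,\ N(x)\leq\eta r\bigr)\leq Ce^{-cr}
 \qquad(p_c\leq p\leq p_3).
\]
\end{proposition}

\begin{proof}
Take $D=\ell+3$, and take $R$ and $p_1$ from Lemma~\ref{lem:straight}. By that
lemma it suffices to consider straight $x$, and we may assume that $r$ is
large. The constants $c_1,C_1,C_2,C_3,C_4$ below do not depend on $\eta$.

Call an index $k$ \emph{free} if it belongs to no defect. A block with a free
index contains fewer than $R$ vertices of $\gamma$. Hence there are at least
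$r/(2R)$ free indices. For a free $k$,
\begin{equation}\label{eq:free}
 i<k\leq j,\quad d_G(Q_i,Q_j)\leq D
 \quad\Longrightarrow\quad
 \text{the span of $[i,j]$ has fewer than $R$ vertices.}
\end{equation}

\medskip\noindent\textbf{One move.}
Let $k\geq R$ be free. Let $e_k$ be the bridge from $Q_{k-1}$ to $Q_k$, and let
$\gamma^+$ be the part of $\gamma$ after $e_k$. By \eqref{eq:free},
$d_G(o,\gamma^+)>D$. Let $u$ be the first vertex of $\gamma$ with
$d_G(u,\gamma^+)\leq D$. This distance is exactly $D$, and $u$ precedes $e_k$.

Choose a geodesic $\hat\sigma=(u,v_0,\ldots,v_{\ell+1},v)$ of $G$ from $u$ to a
vertex $v\in\gamma^+$. Let $\sigma=(v_0,\ldots,v_{\ell+1})$ and
$\hat Z=Z(\sigma)\cup\{v_0,v_{\ell+1}\}$. Every vertex of $\hat Z$ has distance
between $1$ and $D-1$ from $\gamma^+$. Therefore $\hat Z$ meets neither
$\gamma^+$ nor the part of $\gamma$ from $o$ to $u$. Every vertex of $\hat Z$
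is also within distance $D$ of both $u$ and $v$. By \eqref{eq:free}, the
following vertices lie within $R$ steps of $e_k$ along $\gamma$: the vertices
$u$ and $v$, and all vertices of $\gamma$ in blocks that meet $\hat Z$.

The \emph{move} $(e_k,\hat\sigma)$ first closes $e_k$ and all edges with an
endpoint in $\hat Z$. It then opens the edges of $\hat\sigma$ and the leaf
edges of one fixed word of $\W$. It prescribes the states of at most $C_1$
edges, all within distance $R+D+1$ of $e_k$.

\medskip\noindent\textbf{Several moves.}
Degrees are bounded and $\gamma$ is self-avoiding. We can therefore select at
least $c_1r$ free indices $k\geq R$ whose bridges are at mutual $G$-distance
greater than $2(R+D+2)$. We call the corresponding moves \emph{available}. They
involve disjoint sets of edges and disjoint stretches of $\gamma$. Apply any
$s$ of them and call the result $\omega'$.

Replacing each stretch of $\gamma$ from $u$ to $v$ by $\hat\sigma$ gives a path
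$\gamma'$ that is open in $\omega'$. Since $\hat\sigma$ is a geodesic of $G$,
we have $d_{\omega'}(o,x)\leq r$.

Removing the $s$ chosen bridges from $\omega$ splits the cluster into $s+1$
consecutive pieces. In $\omega'$, the only connections between different
pieces are the paths $\hat\sigma$. The $j$th of them joins the $j$th piece to
the next, and it has no other attachments apart from its leaves. Hence each of
the $s$ slots $\sigma$ is a gate for $x$ in $\omega'$.

We also need an upper bound on the number of gates:
\begin{equation}\label{eq:newgates}
 N(x;\omega')\leq N(x;\omega)+C_2s.
\end{equation}
Every gate $\sigma'$ of $\omega'$ is a subpath of $\gamma'$. For each move,
only boundedly many sets $\mathcal E(\sigma')$ contain an edge prescribed by
that move. Any other gate $\sigma'$ is a subpath of $\gamma$ and carries the
same word in $\omega$. If it was not a gate in $\omega$, then one of its edges
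lay on a cycle in some block $Q_i$. That cycle is broken in $\omega'$, so $Q_i$
meets one of the sets $\hat Z$. The edge is then within $R$ steps of a chosen
bridge. This proves \eqref{eq:newgates}.

\medskip\noindent\textbf{Counting.}
Put $s=\lfloor\eta r\rfloor$, where $\eta<c_1$. Let $\mathcal A$ be the event
that $d_\omega(o,x)=r$, that $x$ is straight, and that $N(x)\leq s$. For a set
$\mathfrak m$ of $s$ moves, let $\mathcal A_{\mathfrak m}\subset\mathcal A$ be
the event that they are all available. Let $\mathcal A'_{\mathfrak m}$ be the
image of $\mathcal A_{\mathfrak m}$ under these moves. With
$p_*=\min(p_c,1-p_1)$, we have for $p_c\leq p\leq p_1$
\[
 \PP_p(\mathcal A_{\mathfrak m})\leq p_*^{-C_1s}\,\PP_p(\mathcal A'_{\mathfrak m}).
\]

Each configuration in $\mathcal A$ lies in at least $(c_1/\eta)^s$ of the
events $\mathcal A_{\mathfrak m}$. A configuration in some
$\mathcal A'_{\mathfrak m}$ has at most $(1+C_2)s$ gates, by
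\eqref{eq:newgates}. The slots of $\mathfrak m$ are among these gates, and each
slot belongs to at most $C_3$ moves. The configuration therefore lies in at
most $2^{(1+C_2)s}C_3^s$ of the events $\mathcal A'_{\mathfrak m}$. Summing
over $\mathfrak m$ gives
\[
 \PP_p(\mathcal A)\leq(C_4\eta)^s\,\PP_p(d_\omega(o,x)\leq r).
\]
Fix $\eta<c_1$ with $C_4\eta\leq e^{-1}$. Now sum over $x$ and apply
\eqref{eq:growth} with $\delta=\eta/2$.
\end{proof}

\subsection{From separating wires to localization}
Let $X_L$ be the open subgraph induced on $B_\omega(o,L)$. Write $H_L$ for its
adjacency operator and $\Pi_E^L$ for the eigenprojections of $H_L$. Set
\[
 M_L(x)=\max_E|\langle\delta_x,\Pi_E^L\delta_o\rangle|\quad(x\in X_L),
 \qquad M_L(x)=0\quad(x\notin X_L).
\]

\begin{proposition}\label{prop:decay}
There are $c_2,C>0$ and $p_4>p_c$ such that, for all $L$ and $r$,
\[
 \E_p\sum_{x:\,d_\omega(o,x)=r}M_L(x)\leq Ce^{-c_2r}\qquad(p_c\leq p\leq p_4).
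\]
\end{proposition}

\begin{proof}
We may assume that $1\leq r\leq L$. Cover $[-\Delta,\Delta]$ by finitely many
intervals $I$ from Lemma~\ref{lem:wire}. It suffices to fix one of them and to
bound the quantity $M(x)\leq1$ obtained by restricting the maximum to $E\in I$.
Proposition~\ref{prop:gates} bounds the contribution of vertices with
$N(x)\leq\eta r$.

Color the slots with finitely many colors, say $K$, so that distinct slots of
the same color have disjoint sets $\mathcal E(\sigma)$. If $N(x)>\eta r$, then
some color has more than $\eta r/K$ gates for $x$.

Fix $x$ and a color. Changing the word of a gate affects only pendant edges,
none of which ends at $o$ or $x$. It therefore preserves the self-avoiding open
paths from $o$ to $x$, the distance $d_\omega(o,x)$, and the set of gates of
this color. Condition on this set of gates and on all edges outside their sets
$\mathcal E(\sigma)$. All words of $\W$ have equally many ones, so the words of
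these gates are then independent and uniform.

If $d_\omega(o,x)=r\leq L$, the gates and their leaves lie in $X_L$, and the
rest of $X_L$ does not depend on their words. Proposition~\ref{prop:chain}
applies. Summing over the colors gives
\[
 \E_p\bigl[M(x);\ d_\omega(o,x)=r,\ N(x)>\eta r\bigr]
 \leq CK\,2^{-\eta r/(11K)}\,\PP_p(d_\omega(o,x)=r).
\]
Sum over $x$ and use \eqref{eq:growth} with $\delta=\eta\log2/(22K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\varepsilon>0$ with $p_c+\varepsilon\leq\min(p_4,p(c_2/4))$. Fix $r$,
and let $\chi$ be the indicator of $\{x:d_\omega(o,x)>r\}$. Put
\[
 \varphi_E=\Pi_E^L\delta_o,\qquad \tau=\sum_{x:\,d_\omega(o,x)>r}M_L(x).
\]
By Cauchy--Schwarz, $\sum_E|\varphi_E(x)|\leq1$. Hence
$\sum_E\|\chi\varphi_E\|^2\leq\tau$.

Let $\mathcal S$ be the set of eigenvalues with
$\|\chi\varphi_E\|^2<\|\varphi_E\|^2/2$. The corresponding normalized vectors
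are orthonormal, and each has at least half of its mass in $B_\omega(o,r)$.
Thus $|\mathcal S|\leq2|B_\omega(o,r)|$. The other eigenvalues satisfy
$\sum_{E\notin\mathcal S}\|\varphi_E\|^2\leq2\tau$. For $|f|\leq1$ we obtain
\[
 \|\chi f(H_L)\delta_o\|^2
 \leq2|\mathcal S|\sum_{E\in\mathcal S}\|\chi\varphi_E\|^2
 +2\sum_{E\notin\mathcal S}\|\varphi_E\|^2
 \leq8|B_\omega(o,r)|\,\tau.
\]
The left side is also at most one. Proposition~\ref{prop:decay}, Markov's
inequality and \eqref{eq:growth} give, uniformly in $L$,
\[
 \E_p\sup_{|f|\leq1}\|\chi f(H_L)\delta_o\|^2
 \leq\PP_p\bigl(|B_\omega(o,r)|>e^{c_2r/2}\bigr)+8e^{c_2r/2}\,\E_p\tau
 \leq Ce^{-c_2r/4}.
\]

Extended by zero, $H_L$ converges strongly to the adjacency operator of the
cluster of $o$. So $f(H_L)\delta_o\to f(A_\omega)\delta_o$ for continuous $f$.
Fatou's lemma proves \eqref{eq:main}, with $c=c_2/4$, for the supremum over
continuous functions. The supremum over Borel functions is the same, by
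approximation in $L^2$ of the spectral measure of $\delta_o$.

By \eqref{eq:main} and the Borel--Cantelli lemma, almost surely there are
finite constants $C_o(\omega)$ such that, for all $o$, $r$ and $|f|\leq1$,
\begin{equation}\label{eq:as}
 \sum_{x:\,d_\omega(o,x)>r}|\langle\delta_x,f(A_\omega)\delta_o\rangle|^2
 \leq C_o(\omega)e^{-cr/2}.
\end{equation}
Taking $f(E)=e^{-itE}$ shows that the orbit of each $\delta_o$ is precompact.
By the RAGE theorem \cite[Chapter~2]{AW}, $\delta_o$ lies in the pure point
subspace. Hence $A_\omega$ has pure point spectrum. Taking $f=\one_{\{E\}}$ in
\eqref{eq:as} shows that the projection of $\delta_o$ onto any eigenspace
decays exponentially, in $d_\omega$ and therefore in $d_G$. These projections
span a dense subspace of the eigenspace. The Gram--Schmidt procedure, applied
within each cluster, gives the required basis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
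A nonamenable transitive graph has degree at least three. Condition
\eqref{eq:L2} holds by \cite{Hyp} in the hyperbolic case and by \cite{OpenAI}
in case (b). For the product in (a) it holds by \cite{Nonuni,L2}, because the
automorphisms of the tree that fix one end, together with the translations of
$\mathbb Z^d$, form a transitive nonunimodular group.

Theorem~\ref{thm:main} now applies. For $p<p_c$ all clusters are finite. At
$p=p_c$ the proof above is unchanged, since
Proposition~\ref{prop:decay} includes that value. Thus the spectrum is almost
surely pure point for every $p\leq p_c+\varepsilon$, and
$p_\ac\geq p_c+\varepsilon$.
\end{proof}

\section*{Statement on the use of artificial intelligence}
This paper, including its proofs, was written by Claude, an AI system. It has
not been refereed.

\end{document}
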